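\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{recall}[theorem]{Recollection}
\newtheorem{observe}[theorem]{Observation}
\newtheorem{setup}[theorem]{Setup}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Z}{\mathbf Z}\newcommand{\QQ}{\mathbf Q}\newcommand{\RR}{\mathbf R}
\newcommand{\cc}{\mathbf C}\newcommand{\FF}{\mathbf F}\newcommand{\E}[1]{\mathbf E_{#1}}
\newcommand{\ku}{\mathrm{ku}}\newcommand{\KU}{\mathrm{KU}}
\newcommand{\SL}{\mathrm{SL}}\newcommand{\GL}{\mathrm{GL}}\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\Alg}{\mathrm{Alg}}\newcommand{\coAlg}{\mathrm{coAlg}}
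\newcommand{\Mod}{\mathrm{Mod}}\newcommand{\Map}{\mathrm{Map}}\newcommand{\Env}{\mathrm{Env}}
\newcommand{\co}{\mathcal O}\newcommand{\cB}{\mathcal B}\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}\newcommand{\cR}{\mathcal R}\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}\newcommand{\cW}{\mathcal W}
\newcommand{\bi}{\mathbf i}\newcommand{\bj}{\mathbf j}\newcommand{\bk}{\mathbf k}\newcommand{\bx}{\mathbf x}
\newcommand{\h}{\mathfrak h}\newcommand{\m}{\mathfrak m}\newcommand{\fd}{\mathfrak d}
\newcommand{\sa}{\mathsf a}\newcommand{\pdb}[1]{\langle #1\rangle}

\title{Lifting reductive groups to complex K-theory}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
Let $H$ be a split reductive group over $\Z$. We determine exactly when $H$ lifts to a flat group scheme over complex K-theory in the setting of $\E3$-rings. The answer is an integrality condition on the root datum. It holds for the Langlands dual of every simply-laced group with torsion-free fundamental group, so that $E_8$, for instance, exists over K-theory. It fails for $\SL_2$ and for all groups which are not simply-laced. After inverting $2$, every simply-laced group lifts. Only tori lift to K-theory in the setting of $\E4$-rings. The lifts are built from the topological K-theory of quiver Hecke algebras, and the obstructions come from the interaction of power operations with a Poisson-Lie structure on $H$.
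\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
\subsection{The dual group over a ring spectrum}

Let $G$ be a complex reductive group. The geometric Satake equivalence \cite{MV} recovers the dual group $\check G$ over $\Z$ from sheaves of abelian groups on the affine Grassmannian. One would like to know what replaces $\check G$ when the coefficients form a ring spectrum $k$. For simply-laced $G$, and for $k$ either K-theory or elliptic cohomology, Devalapurkar \cite{Dev} proved a Satake theorem over the regular locus. It describes a $\pi_0(k)$-linear degeneration of the topological category. A comparable description of the category itself calls for a dual group over $k$. The existence of such a group is raised in \cite[\S4]{Dev}, and is left open there already for $\SL_2$ over K-theory.

\begin{definition}
Let $k$ be $\ku$, $\KU$ or $\ku[1/2]$. Let $M$ be an affine monoid scheme over $\Z$ such that $\co(M)$ is a free abelian group. An \emph{$\E n$-lift of $M$ to $k$} is an object
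$$A\in\coAlg(\Alg_{\E n}(\Mod_k))$$
which is free as a $k$-module on generators of degree zero, together with an isomorphism of bialgebras $\pi_0A\cong\co(M)\otimes\pi_0k$. Here $\coAlg$ denotes coherently coassociative counital coalgebras.
\end{definition}

Tori lift, by means of group rings. For nonabelian reductive groups, the results we know of in the literature are negative. Szafarczyk \cite[Example 4.4.3]{Sza} showed that for $n\geq2$, $\GL_n$ does not lift to a spectral group scheme over the sphere. Devalapurkar \cite[Appendix A]{Dev} showed that $\SL_2$ does not lift to an $\E4$-scheme over $\ku$ compatibly with its projections to the affine plane, and pointed out that his argument says nothing about $\E3$-rings. Both arguments extract a lift of Frobenius from power operations. For related discussion, see \cite[\S10]{Lur}.

\subsection{The classification}

Let $H$ be a split reductive group over $\Z$, with character lattice $X$, roots $\Phi$ and simple roots $\Pi$. Our main result is the following.

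\begin{theorem}\label{thm:main}
The following conditions are equivalent.
\begin{enumerate}
\item[(a)] $H$ has an $\E3$-lift to $\ku$.
\item[(b)] $H$ has an $\E3$-lift to $\KU$.
\item[(c)] There are cocharacters $\nu_\alpha$, for $\alpha\in\Pi$, such that
\begin{equation}\label{eq:cartan}
\pdb{\gamma,\nu_\alpha}+\pdb{\alpha,\nu_\gamma}=\pdb{\gamma,\alpha^\vee}\qquad\text{for all }\alpha,\gamma\in\Pi.
\end{equation}
\end{enumerate}
Moreover, $H$ has an $\E4$-lift to $\ku$ or $\KU$ only if it is a torus.
\end{theorem}

Condition (c) makes the Cartan matrix symmetric. Thus the ADE diagrams are singled out by a lifting problem in stable homotopy theory. The condition also depends on the isogeny type, but only at the prime $2$.

\begin{corollary}\label{cor:main}
\begin{enumerate}
\item[(a)] If $H$ is simply-laced and $X/\Z\Phi$ has no $2$-torsion, then $H$ has an $\E3$-lift to $\ku$. In particular, an adjoint group has such a lift if and only if it is simply-laced.
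\item[(b)] $\SL_n$ has an $\E3$-lift to $\ku$ if and only if $n$ is odd. The simply-connected group of type $E_7$ has none.
\item[(c)] Every simply-laced $H$ has an $\E3$-lift to $\ku[1/2]$.
\end{enumerate}
\end{corollary}

If $H=\check G$, then $X/\Z\Phi=\pi_1(G)$. So the dual group exists over K-theory whenever $G$ is simply-laced with torsion-free fundamental group. These are the hypotheses of the $G$-equivariant K-theoretic results of \cite{Dev}.

\begin{remark}
The comodules over an $\E3$-lift form an $\E3$-monoidal $\infty$-category (see \cite{Bea}), which plays the role of $\mathrm{Rep}(H)$. We do not compare it here with sheaves on the affine Grassmannian, and we make no claim about uniqueness of lifts.
\end{remark}

\subsection{Outline}

In \S\ref{sec:borel}, we use Kempf vanishing to show that a lift of a Borel subgroup $B=TN$ extends to a lift of $H$.

Khovanov and Lauda \cite{KL} identified $\co(N)$ with a Grothendieck group of modules over the quiver Hecke algebras of \cite{KL,Rou}. We replace this group by topological K-theory. A module has a spectrum in $\cc$, and induction is commutative on modules with disjoint spectra. This is the phenomenon behind the R-matrices of Kang--Kashiwara--Kim \cite{KKK}. It supplies two directions of the $\E3$-structure, and induction supplies the third. We incorporate the torus by a categorical form of Radford's biproduct \cite{Rad}, which is where the $\nu_\alpha$ enter.

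The main difficulty is the coproduct. Induction and restriction satisfy the bialgebra axiom only up to the Mackey filtration. Versions of this coherence problem are studied in \cite{GGK,Pen,DW}. In \S\ref{sec:klr} and \S\ref{sec:lattices}, we realize all composites of induction and restriction as lattices in a generic bimodule, and prove that the relevant spaces of lattices are contractible. In \S\ref{sec:K} we pass to K-theory.

The obstructions are found in \S\ref{sec:power}. As in \cite{Dev}, we use a power operation. For $\E3$-rings it is a K-theoretic form of Cohen's top operation \cite{Coh}. Its addition formula mixes that of a $\delta$-ring with that of a restricted Poisson algebra \cite{BK}. The prime $2$ forces an integrality condition and excludes double bonds, and the prime $3$ excludes $G_2$. The proofs are assembled in \S\ref{sec:end}.

\subsection{Notation and terminology}

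We write $T\subseteq B=TN$ for the maximal torus and the Borel subgroup of negative roots. A module over a ring spectrum is \emph{free} if it is a countable sum of unshifted copies of the ring. Intervals are open and nonempty. We write $I<I'$ if $I$ and $I'$ are disjoint and $I$ lies to the left. A linear category is regarded as a ring with several objects, and $\cR(\bi,\bj)$ denotes the morphisms from $\bi$ to $\bj$.

\section{Reduction to a Borel subgroup}\label{sec:borel}

\begin{recall}\label{rec:formal}
Algebras and coalgebras over an $\infty$-operad $\mathcal P$ are symmetric monoidal functors out of its envelope $\Env(\mathcal P)$ and out of $\Env(\mathcal P)^{\mathrm{op}}$, respectively. Symmetric monoidal functors form the internal Hom for a symmetric tensor product of symmetric monoidal $\infty$-categories \cite{GGN}. Hence passing to algebras commutes with passing to coalgebras. In particular, a lift is also an $\E n$-algebra in coalgebras.

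Let $q:\cC\to\mathcal D$ be a symmetric monoidal functor, let $A$ be a $\mathcal P$-algebra in $\cC$, and let $R\to q(A)$ be a map of $\mathcal P$-algebras. If the underlying map has a $q$-Cartesian lift $A'\to A$, then this lift refines to a map of $\mathcal P$-algebras over the given one. This is a case of \cite[Proposition 3.2.2.1]{HA}. Dually, coalgebra structures transfer along coCartesian lifts.
\end{recall}

\begin{lemma}\label{lem:etale}
Let $M'\to M$ be a homomorphism of affine monoids whose coordinate rings are free abelian groups, and suppose it is \'etale over $\pi_0k$. If $M$ has an $\E3$-lift to $k\in\{\ku,\ku[1/2]\}$, then so does $M'$.
\end{lemma}
\begin{proof}
Let $A$ be an $\E3$-$k$-algebra. By \cite[\S7.5.4]{HA}, an \'etale map $\pi_0A\to R'$ lifts to a map $A\to A'$ with $\pi_*A'=R'\otimes_{\pi_0A}\pi_*A$, and $\Map_{A/}(A',C)\simeq\mathrm{Hom}_{\pi_0A}(R',\pi_0C)$ for all $C$. So $A\to A'$ is coCartesian for the symmetric monoidal functor $\pi_0$ on connective $\E3$-$k$-algebras. Apply Recollection \ref{rec:formal}.
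\end{proof}

\begin{prop}\label{prop:borel}
If $B$ has an $\E3$-lift to $\ku$, then so does $H$.
\end{prop}

Let $\cC(k)$ denote the $\infty$-category of coalgebras in free $k$-modules, and let $\mathrm{res}:\co(H)\to\co(B)$ be restriction.

\begin{lemma}\label{lem:cartesian}
Let $k$ be $\tau_{\le2n}\ku$ or the trivial square-zero extension $\Z\oplus\Sigma^{2n+1}\Z$. Every morphism $A'\to A$ of $\cC(k)$ lifting $\mathrm{res}$ is Cartesian for $\pi_0:\cC(k)\to\cC(\Z)$.
\end{lemma}
\begin{proof}
Let $\cW_k$ be the ind-completion of the opposite of the $\infty$-category of $k$-modules with countable homotopy groups. It is stable and presentably symmetric monoidal, and our morphism becomes a map of algebras $A\to A'$ in $\cW_k$. Base change $\cW_k\to\cW_\Z$ is conservative, since $k$ is a finite extension of shifts of $\Z$.

We claim that $A'\otimes_AA'\to A'$ is an equivalence in $\cW_k$. It suffices to take $k=\Z$. The source is then the tower of partial totalizations of $\co(H\times B^\bullet\times H)$. This complex computes the cohomology of the structure sheaf of $H\times^BH\cong H/B\times H$. By Kempf vanishing \cite[II.4.5, II.8.8]{Jan}, we have $R\Gamma(H/B,\co)=\Z$, so the complex is a resolution of $\co(H)$. The cofiber of $\co(H)\to\mathrm{Tot}_n$ is therefore concentrated in degree $-n$. It is a subgroup of the next term of the complex, hence free. The transition maps between these cofibers are thus null, which proves the claim.

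It follows that extension of scalars exhibits right $A'$-modules as the $\cW_k$-linear localization of right $A$-modules at the map $A\to A'$. Algebra maps are the same as pointed, linear, colimit-preserving functors between module categories \cite[Theorem 4.8.5.11]{HA}. So for any algebra $C$, the map $\Map(A',C)\to\Map(A,C)$ is the inclusion of those components for which $C\to A'\otimes_AC$ is an equivalence. This condition can be checked after base change to $\Z$, where the same description applies. This is the Cartesian property.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:borel}]
Let $A$ lift $B$, and put $k_n=\tau_{\le2n}\ku$. Then $k_n=k_{n-1}\times_{k'}\Z$, where $k'=\Z\oplus\Sigma^{2n+1}\Z$. The $\infty$-categories of free modules carry these pullbacks, and the limit $\ku=\lim k_n$, to limits. Indeed, their mapping spaces do so, and all of them have the same homotopy category. Hence the same holds for $\cC(-)$.

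Suppose $\mathrm{res}$ has been lifted to a morphism with target $A\otimes_\ku k_{n-1}$. Its base change to $k'$ and the base change of $\mathrm{res}$ along $\Z\to k'$ have the same target. Both are Cartesian by Lemma \ref{lem:cartesian}, so they are equivalent, and they glue to a lift over $k_n$. In the limit we get a Cartesian lift $A'\to A$ in $\cC(\ku)$. Since $\mathrm{res}$ is a map of bialgebras, Recollection \ref{rec:formal} makes $A'$ an $\E3$-algebra in $\cC(\ku)$ lifting $\co(H)$.
\end{proof}

\section{Quiver Hecke algebras and boxes}\label{sec:klr}

\begin{setup}
Until the end of \S\ref{sec:K}, fix cocharacters satisfying \eqref{eq:cartan}. Choose a basis $(\varpi_j)$ of $X$ dual to a basis of dominant cocharacters. (Extend a primitive strictly dominant cocharacter to a basis, and add large multiples of it to the other vectors.) Each simple root is then $\alpha=\sum_jm_j(\alpha)\varpi_j$ with $m_j(\alpha)\ge0$. Let $X^+$ be the monoid generated by the $\varpi_j$.
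\end{setup}

\begin{definition}
A \emph{box} is a triple $(D,I,J)$, where $I,J$ are intervals and $D\subseteq\cc$ is a product of two intervals. An object of $\cB$ is a finite set $S$ of \emph{vertices}, with a box $(D_s,I_s,J_s)$ for each $s\in S$. A morphism $E:S\to S'$ is a subset of $S\times S'$, whose elements are written as \emph{edges} $s\to t$, such that:
\begin{enumerate}
\item if $s\to t$, then $D_s\times I_s\subseteq D_t\times I_t$ and $J_s\supseteq J_t$;
\item for each $t$, the sets $D_s\times I_s$ with $s\to t$ are pairwise disjoint;
\item for each $s$, the intervals $J_t$ with $s\to t$ are pairwise disjoint.
\end{enumerate}
Morphisms are composed as relations, and disjoint union makes $\cB$ symmetric monoidal. By (1) and (3), an edge $s\to r$ of a composite comes from a \emph{unique} path $s\to t\to r$.
\end{definition}

Several edges into a vertex will encode a product, and several edges out of a vertex a coproduct.

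\begin{definition}
A \emph{word} $\bi$ on $S$ assigns to each $s\in S$ a finite sequence of \emph{letters} and a \emph{weight} $\sum_j\lambda_{s,j}\varpi_j\in X^+$. Each letter $a$ has a vertex $s_a$ and a \emph{color} $\alpha_a\in\Pi$. The \emph{degree} at $s$ is the sum of the colors at $s$. Words with the same degrees and weights form a \emph{block}.

Take a variable $x_a$ for each letter, and a monic polynomial $z_{s,j}(y)$ of degree $\lambda_{s,j}$ with indeterminate coefficients for each $s,j$. In the polynomial ring over $\cc$ on these variables and coefficients, invert $x_a-x_b$ whenever $D_{s_a}\cap D_{s_b}=\emptyset$, and $z_{s,j}(x_a)$ whenever $D_{s_a}\cap D_s=\emptyset$. Call the result $\co_\bi$. Let $\cF_\bi$ be obtained by further inverting all $x_a-x_b$ with $a\ne b$, and $z_{s,j}(x_a)$ whenever $I_{s_a}\cap I_s=\emptyset$. Let $U_\bi$ be the set of closed points of $\co_\bi$ at which each $x_a$ lies in $D_{s_a}$ and the roots of each $z_{s,j}$ lie in $D_s$.
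\end{definition}

\begin{definition}
Let $E:S\to S'$, and let $\bi,\bj$ be words on $S,S'$. A \emph{diagram} $w:\bi\to\bj$ over $E$ is a color-preserving bijection of letters with two properties. First, writing $t_a=s_{w(a)}$, we have $s_a\to t_a$ for all $a$. Second, the two sides of the second formula below have the same degree in $y$:
\begin{equation}\label{eq:pullback}
w^*x_{w(a)}=x_a,\qquad
w^*z_{t,j}(y)=\prod_{s\to t}\Big(z_{s,j}(y)\prod_{s_b=s,\ J_{t_b}<J_t}(y-x_b)^{m_j(\alpha_b)}\Big).
\end{equation}
A diagram over an identity morphism is a \emph{permutation}.
\end{definition}

Disjointness of the $D$'s or $I$'s of two target vertices passes to their sources. So \eqref{eq:pullback} defines maps $\co_\bj\to\co_\bi$ and $\cF_\bj\to\cF_\bi$, and $w(U_\bi)\subseteq U_\bj$. Diagrams compose, and $(uw)^*=w^*u^*$. To see this, take a path $s\to t\to r$ and a letter $b$ travelling along $s\to t_b\to r_b$. If $t_b\neq t$, then $J_{r_b}<J_r$ if and only if $J_{t_b}<J_t$. If $t_b=t$, the factor for $b$ is supplied by $u^*$. We may therefore put
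$$\cF_E(\bi,\bj)=\bigoplus_{w:\bi\to\bj}w\,\cF_\bi,\qquad (ug)(wf)=uw\cdot w^*(g)f.$$
We abbreviate
$$[a,b]=(x_a-x_b)^{-\pdb{\alpha_b,\nu_{\alpha_a}}},\qquad [a,s]=\prod_jz_{s,j}(x_a)^{-\pdb{\varpi_j,\nu_{\alpha_a}}}.$$

\begin{definition}
Let $\sigma$ be the permutation exchanging a letter $a$ with the next letter $b$ at the same vertex. Put $\tau_\sigma=\sigma[a,b]$ if $\alpha_a\ne\alpha_b$, and $\tau_\sigma=(\sigma+1)[a,b]$ if $\alpha_a=\alpha_b$. In the second case $[a,b]=(x_a-x_b)^{-1}$, and $\tau_\sigma$ is the divided difference operator. Let $\cR_S\subseteq\cF_{\mathrm{id}_S}$ be generated by the $\co_\bi$ and the $\tau_\sigma$.
\end{definition}

\begin{recall}\label{rec:klr}
For one vertex, weight zero and degree $d$, this is the quiver Hecke algebra $R_d$. Indeed, conjugation by products of powers of the $x_a-x_b$ changes the form $\pdb{\gamma,\nu_\alpha}$ by an arbitrary alternating form. By \eqref{eq:cartan}, we can turn it into the Euler form of an orientation of the Dynkin diagram. The generators are then, up to sign, those of the faithful polynomial representation \cite{KL,Rou,VV}. In general, a block of $\cR_S$ is obtained from $\bigotimes_sR_{d_s}$ by adjoining the coefficients of the $z_{s,j}$ and inverting a central element. We use three facts.
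\begin{enumerate}
\item[(R1)] Fix a reduced expression for each permutation $\rho$. The corresponding products of the $\tau_\sigma$ form a basis of $\cR_S(\bi,\bj)$ over $\co_\bi$ \cite[Theorem 2.5]{KL}.
\item[(R2)] The graded algebra $R_d$ is the equivariant Ext algebra of a sum of shifted simple perverse sheaves \cite{VV}. Hence it is graded Morita equivalent to a nonnegatively graded algebra whose degree zero part is a product of copies of $\cc$. Here $\deg x_a=2$, and $R_d$ is finite over the central subalgebra of symmetric polynomials.
\item[(R3)] Let $G_0(R_d)$ be the Grothendieck group of finite-dimensional modules on which the $x_a$ are nilpotent. Under induction and restriction, $\bigoplus_dG_0(R_d)$ is the graded bialgebra $\co(N)$. This is \cite[Theorem 1.1]{KL}, dualized and specialized at $q=1$.
\end{enumerate}
\end{recall}

We now introduce a local version of the Bruhat order on diagrams.

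\begin{definition}
For letters of a word, write $a\prec_Ib$ if $a$ precedes $b$ at the same vertex, or if $I_{s_a}<I_{s_b}$. Define $\prec_J$ in the same way. These are partial orders. A diagram $w$ is
\begin{itemize}
\item \emph{source-reduced} if $w(a)\prec_Jw(b)$ whenever $a$ precedes $b$ at the same vertex;
\item \emph{target-reduced} if $w(a)$ precedes $w(b)$ whenever $a\prec_Ib$ and $t_a=t_b$.
\end{itemize}
As $\rho$ runs over permutations, each \emph{source coset} $\{w\rho\}$ contains a source-reduced diagram, and each \emph{target coset} $\{\rho w\}$ contains a target-reduced one.

Let $\bx$ be a closed point of $\co_\bi$. Letters $a,b$ \emph{collide} at $\bx$ if $\alpha_a=\alpha_b$ and $x_a(\bx)=x_b(\bx)$. Suppose that $a,b$ collide, $a\prec_Ib$ and $w(b)\prec_Jw(a)$. If $w\circ(a\,b)$ is again a diagram $\bi\to\bj$ over $E$, we say it is obtained from $w$ by a \emph{move}. Write $v\le_\bx w$ if $v$ is obtained from $w$ by a sequence of moves.
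\end{definition}

Choose numbers $p_a\in I_{s_a}$ for the letters of $\bi$ and $q_c\in J_{s_c}$ for those of $\bj$, weakly increasing at each vertex, and put
\begin{equation}\label{eq:height}
h(w)=-\sum_ap_aq_{w(a)}.
\end{equation}
A move lowers $h$ by $(p_b-p_a)(q_{w(a)}-q_{w(b)})\geq0$. Taking $p$ and $q$ strictly increasing shows that $\le_\bx$ is a partial order. We will often use the following consequence of axiom (2):
\begin{equation}\label{eq:comparable}
\text{if $a\ne b$ and $t_a=t_b$, then $a,b$ are $\prec_I$-comparable or $x_a-x_b\in\co_\bi^\times$.}
\end{equation}

\begin{lemma}\label{lem:order}
Let $w:\bi\to\bj$ and $u:\bj\to\bk$ be diagrams. Let $w'\le_\bx w$ and $u'\le_{w(\bx)}u$.
\begin{enumerate}
\item[(a)] If $w$ is target-reduced, then $u'w\le_\bx uw$.
\item[(b)] If $u$ is source-reduced, then $uw'\le_\bx uw$.
\item[(c)] Let $\sigma$ exchange $w(a)$ with the next letter $w(b)$. If $a,b$ collide, assume $a\prec_Ib$, so that $w<_\bx\sigma w$. Then $\sigma w'\le_\bx\sigma w$.
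\item[(d)] If $w$ is target-reduced, then $u'w'\le_\bx uw$, with equality only if $u'=u$ and $w'=w$.
\end{enumerate}
\end{lemma}
\begin{proof}
In (a), if $a,b$ collide and $w(a)\prec_Iw(b)$, then $a\prec_Ib$, by axiom (1) and \eqref{eq:comparable}. So moves of $u$ give moves of $uw$. In (b), $u$ preserves $\prec_J$, so moves of $w$ give moves of $uw$.

For (c), induct on the number of moves. Suppose that $v\le_\bx w$, that $\sigma v\le_\bx\sigma w$, and that $v'$ is obtained from $v$ by a move. Either $\sigma v'$ is obtained from $\sigma v$ by a move, or $\sigma v'=v$. The second case occurs only if $a,b$ collide, and then $v\le_\bx w<_\bx\sigma w$.

For (d), write $u'=u''\rho$ with $u''$ source-reduced. Each step of a reduced expression for $\rho$ exchanges two letters which are still in their original order. By \eqref{eq:comparable}, part (c) applies at each step, so $\rho w'\le_\bx\rho w$. Now (b) and (a) give $u'w'\le_\bx u'w\le_\bx uw$, and both assertions follow.
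\end{proof}

Finally, define the \emph{leading coefficient} of a diagram by
$$c_w=\prod_a\ \prod_{s\to t_a}\Big([a,s]^{\epsilon(a,s)}\prod_{\substack{s_b=s,\ a\prec_Ib\\ w(b)\prec_Jw(a)}}[a,b]\Big)\in\cF_\bi^\times,$$
where $\epsilon(a,s)$ is $1$ if $I_{s_a}<I_s$ and is $0$ otherwise. The basis in (R1) is triangular with respect to the permutations, with diagonal entries $c_\rho$.

\begin{lemma}\label{lem:cocycle}
If $w$ is target-reduced, then $c_{uw}\in\co_\bi^\times\, w^*(c_u)c_w$ for every $u$. If $w$ is source-reduced and $\rho$ is a permutation, then $c_{w\rho}=\rho^*(c_w)c_\rho$.
\end{lemma}
\begin{proof}
In the second statement, $c_\rho$ supplies the factors for pairs of letters at the same source vertex, and $\rho^*(c_w)$ supplies the others.

For the first, let $s_a\to t_a\to r_a$ be the path of $a$. By \eqref{eq:pullback},
$$w^*[w(a),t]=\prod_{s\to t}\Big([a,s]\prod_{s_b=s,\ J_{t_b}<J_t}[a,b]\Big).$$
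So on both sides the factors are grouped by a letter $a$ and a path $s\to t\to r_a$, and have the form $[a,s]$, or $[a,b]$ with $s_b=s$. Fix $a$ and the path. If $t_b\ne t$, then $uw(b)\prec_Juw(a)$ if and only if $J_{t_b}<J_t$.

Suppose $t=t_a$. Then $[a,s]$, and the $[a,b]$ with $t_b\ne t$, occur in $c_{uw}$ exactly when they occur in $c_w$. If $t_b=t$ and $[a,b]$ is not a unit, then by \eqref{eq:comparable}, $a\prec_Ib$ if and only if $w(a)$ precedes $w(b)$. So $[a,b]$ occurs in $c_{uw}$ exactly when it occurs in $w^*c_u$.

Suppose $t\ne t_a$. If $D_t\cap D_{t_a}=\emptyset$, all factors are units. If $I_t<I_{t_a}$, there are none. Otherwise $I_{t_a}<I_t$, and $c_{uw}$ contains $[a,s]$ and those $[a,b]$ with $uw(b)\prec_Juw(a)$. On the other side, $w^*[w(a),t]$ supplies $[a,s]$ and the factors with $t_b\ne t$. The terms $w^*[w(a),w(b)]$ supply those with $t_b=t$.
\end{proof}

\section{The space of lattices}\label{sec:lattices}

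Let $\Lambda$ be a commutative $\cc$-algebra. In this section, modules over $\cR_S$ and $\co_\bi$ are understood to be $\Lambda$-linear.

\begin{definition}
An element of $\cF_E(\bi,\bj)\otimes\Lambda$ is \emph{adapted to $(w,\bx)$} if it has the form
$$wc_wg+\sum_{v<_\bx w}vf_v,\qquad g\in\co_\bi,\quad g(\bx)\neq0,\quad f_v\in\cF_\bi\otimes\Lambda.$$
A \emph{lattice} over $E:S\to S'$ is an $(\cR_{S'},\cR_S)$-sub-bimodule $P\subseteq\cF_E\otimes\Lambda$ with the following property. For all $\bi,\bj,\bx$, there are elements $\tau_w\in P(\bi,\bj)$ adapted to $(w,\bx)$, one for each $w:\bi\to\bj$, which span the localization $P(\bi,\bj)_\bx$ over $\co_{\bi,\bx}\otimes\Lambda$. Let $\cL_E(\Lambda)$ be the set of lattices.
\end{definition}

By triangularity, the $\tau_w$ form a basis. So lattices are preserved by base change, and $\cL_E$ is a functor of $\Lambda$. Let $\Lambda_n$ be the algebra of continuous complex functions on the $n$-simplex.

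\begin{theorem}\label{thm:lattices}
The sets $\cL_E(\Lambda)$ are the morphisms lying over $E$ in a symmetric monoidal category $\widetilde\cB(\Lambda)\to\cB$, which has the same objects as $\cB$ and is functorial in $\Lambda$. For each $E$, the simplicial set $\cL_E(\Lambda_\bullet)$ is contractible.
\end{theorem}

\begin{example}
Let $E$ join two sources with the same $D$ to two targets by all four edges. Put one letter of color $\alpha$ at each vertex, and give the sources weight zero. There are two diagrams, $1$ and $\sigma$. The elements $1$ and $(\sigma+t)/(x_a-x_b)$ describe a path of lattices. At $t=1$ we get induction followed by restriction. At $t=0$ we get the associated graded of the Mackey filtration, which is the other side of the bialgebra axiom. On that side, the denominator is supplied by the polynomials $z_{s,j}$.
\end{example}

The proof needs some preparation.

\begin{observe}\label{obs}
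(a) Consider a family in $P(\bi,\bj)_\bx$ which is triangular for some ordering of the diagrams, with diagonal entries $c_w$ up to units. It is a basis, because its determinant agrees with that of the $\tau_w$ up to a unit. In particular, an inclusion of lattices is an equality.

(b) Fix $\bi$. In \eqref{eq:height}, take $p$ strictly increasing and let $q$ depend only on the vertex. Then $h$ is constant on target cosets, and a move which changes the coset strictly lowers $h$. Order the cosets by $h$, breaking ties arbitrarily. This gives a finite filtration of $P(\bi,-)$ by $(\cR_{S'},\co_\bi)$-bimodules. Each graded piece lies in the span of one coset, and has a local basis obtained by truncating the $\tau_w$ to that coset. A target-reduced $w$ admits no move within its coset. Hence the graded piece contains $wc_w$ locally at every $\bx$, and so globally. By Lemma \ref{lem:cocycle}, (R1) and the argument of (a), the graded piece is $\cR_{S'}\,wc_w\,\co_\bi$.

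(c) Fix $\bj$ and a block of source words, and exchange the roles of $p$ and $q$. In the same way, $P(-,\bj)$ has a finite filtration by $(\co_\bj,\cR_S)$-bimodules with graded pieces $wc_w\cR_S$, where $w$ runs over source-reduced diagrams. These are free right $\cR_S$-modules on one generator.
\end{observe}

\begin{lemma}\label{lem:unit}
$\cR_S$ is a lattice over $\mathrm{id}_S$.
\end{lemma}
\begin{proof}
Fix $\bx$ and a reduced expression for $\rho$, and form the product of the $\tau_\sigma$ with one change. If $\sigma$ exchanges letters of the same color which do not collide, use $\sigma=\tau_\sigma(x_a-x_b)-1$ in place of $\tau_\sigma$. By induction and Lemma \ref{lem:order}(c), the product is adapted to $(\rho,\bx)$. These elements span the localization, by comparison of determinants with (R1).
\end{proof}

\begin{lemma}\label{lem:compose}
Let $P$ and $Q$ be lattices over $E:S\to S'$ and $E':S'\to S''$. The multiplication map $Q\otimes_{\cR_{S'}}P\to\cF_{E'E}\otimes\Lambda$ is injective, and its image $QP$ is a lattice.
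\end{lemma}
\begin{proof}
Fix $\bi$, $\bk$ and $\bx$. Choose a target-reduced $w:\bi\to\bj_w$ in each target coset. Every diagram $\bi\to\bk$ over $E'E$ is uniquely of the form $uw$ with $w$ one of these.

Filter $P(\bi,-)_\bx$ as in Observation \ref{obs}(b). The tensor product of $Q(-,\bk)$ with the graded piece of $w$ is a quotient of $Q(\bj_w,\bk)\otimes_{\co_{\bj_w}}\co_{\bi,\bx}$. By right exactness, $(Q\otimes_{\cR_{S'}}P)(\bi,\bk)_\bx$ is therefore spanned by the elements $\tau_u\otimes\tau_w$, where $\tau_u$ is adapted to $(u,w(\bx))$. By Lemmas \ref{lem:order}(d) and \ref{lem:cocycle}, the product $\tau_u\tau_w$ is adapted to $(uw,\bx)$. These products are linearly independent, which proves both claims.
\end{proof}

\begin{lemma}\label{lem:nonempty}
There is a lattice over every $E$.
\end{lemma}
\begin{proof}
The morphism $E$ factors through the object with one box $(D_s,I_s,J_t)$ for each edge $s\to t$. By Lemma \ref{lem:compose}, it suffices to treat two cases.

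Suppose each target vertex meets exactly one edge. Then the diagrams $\bi\to\bj$, if there are any, lie in one source coset. Its source-reduced element $w$ cuts each sequence into consecutive pieces, and $c_w=1$. Put $P=w\cR_S$. It is stable on the left, since $w$ carries the generators of $\cR_{S'}$ into $\cR_S$. It is a lattice by Lemmas \ref{lem:unit}, \ref{lem:order}(b) and \ref{lem:cocycle}.

Suppose each source vertex meets exactly one edge. Then the diagrams out of $\bi$ form one target coset. Choose a total order on $S$ refining the order of the $I_s$, and let $w$ concatenate sequences in this order. Put $P=\cR_{S'}\,wc_w\,\co_\bi$. Here $c_w$ is a product of factors $[a,s]$ and is invariant under permutations. Also $w\tau_\sigma=\tau_{\sigma'}w$ for the corresponding exchange $\sigma'$ in the target. So $P$ is stable on the right, by (R1). It is a lattice by Lemmas \ref{lem:unit}, \ref{lem:order}(a) and \ref{lem:cocycle}.
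\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lattices}]
Lemmas \ref{lem:unit} and \ref{lem:compose} define the category. For lattices $P_1,P_2$ over $E_1,E_2$, let $P_1\boxtimes P_2$ be the right $\co_\bi$-span of $P_1\otimes_\Lambda P_2$ in $\cF_{E_1\sqcup E_2}\otimes\Lambda$. Products of adapted bases are adapted bases. An element $g$ which is newly inverted in $\co_\bj$ acts triangularly, with units $w^*g$ on the diagonal, hence invertibly. So $P_1\boxtimes P_2$ is a bimodule, and is a lattice. Compatibility of $\boxtimes$ with composition holds because one side contains the other. The symmetry is given by relabelling vertices.

We contract $\cL_E$ by a Rees construction. In \eqref{eq:height}, let both $p$ and $q$ depend only on the vertex. Then $h$ is invariant under permutations on both sides, so the formal rescaling $\theta(wf)=t^{-h(w)}wf$ commutes with both actions. Let $P_{\le c}\subseteq P$ consist of the elements involving only diagrams with $h\le c$. It is a sub-bimodule, with local basis $\{\tau_w:h(w)\le c\}$. Let $P^t$ be the span of all $t^c\theta(P_{\le c})$ over the monoid algebra $\Lambda[t^{\RR_{\ge0}}]$. This is a lattice, with adapted bases
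$$t^{h(w)}\theta(\tau_w)=wc_wg+\sum_{v<_\bx w}t^{h(w)-h(v)}vf_v.$$
It is natural in $\Lambda$, and specializes to $P$ at $t=1$. Substituting for $t$ the functions given by simplicial maps $\Delta^n\to\Delta^1$, we obtain a simplicial homotopy from the identity to $P\mapsto P^0$.

By Lemma \ref{lem:nonempty}, it remains to show that $P^0$ does not depend on $P$. If $w_0$ is both source- and target-reduced, every move from $w_0$ strictly lowers $h$. So $P^0$ contains $w_0c_{w_0}$, locally and hence globally. Let $P_E\subseteq P^0$ be the bimodule generated by these elements. It depends only on $E$.

Any diagram can be written as $w=\rho w_0\rho'$, with $w_0$ as above and $w_0\rho'$ target-reduced. To do so, first sort each target sequence by source vertex and then by position, using a total order on $S$ as in Lemma \ref{lem:nonempty}. Then sort each source sequence by $\prec_J$ of the images. Take $\tau_{\rho'}$ and $\tau_\rho$ adapted at $\bx$ and at $w_0\rho'(\bx)$, respectively. By Lemma \ref{lem:order}(b),(d) and Lemma \ref{lem:cocycle}, the element $\tau_\rho\, w_0c_{w_0}\,\tau_{\rho'}\in P_E$ is adapted to $(w,\bx)$. Observation \ref{obs}(a) now gives $P^0=P_E$.
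\end{proof}

\section{Topological K-theory}\label{sec:K}

\begin{theorem}\label{thm:exist}
If \eqref{eq:cartan} has a solution, then $H$ has an $\E3$-lift to $\ku$.
\end{theorem}

\begin{construction}
Let $\cM_S(\Lambda_n)$ be the groupoid of left $\cR_S\otimes\Lambda_n$-modules $M=\bigoplus_\bi M(\bi)$ which are finitely generated projective over $\Lambda_n$, and such that the fiber of $M(\bi)$ at each point of the simplex is supported in $U_\bi$.

A lattice $P\in\cL_E(\Lambda_n)$ gives a functor $P\otimes_{\cR_S}-:\cM_S(\Lambda_n)\to\cM_{S'}(\Lambda_n)$. Indeed, by Observation \ref{obs}(c), $(P\otimes M)(\bj)$ has a finite filtration with graded pieces $M(\bi)$, indexed by source-reduced diagrams $w:\bi\to\bj$. The ring $\co_\bj$ acts on such a piece through $w^*$, and $w(U_\bi)\subseteq U_\bj$.

Under direct sum and tensor product, $\cM_S(\Lambda_\bullet)$ is a module over the simplicial semiring groupoid $\cM_\emptyset(\Lambda_\bullet)$ of vector bundles. By Lemma \ref{lem:compose}, composition of lattices is compatible with composition of functors. Similarly, $\boxtimes$ is compatible with external tensor product, since the elements being inverted act invertibly on our modules. All these isomorphisms are the canonical ones for tensor products. They satisfy the usual identities and commute with change of $\Lambda$, and for groupoids no further coherence is needed. So $S\mapsto\cM_S(\Lambda_\bullet)$ is a lax symmetric monoidal functor, enriched in simplicial spaces, from $\widetilde\cB(\Lambda_\bullet)$ to modules over $\cM_\emptyset(\Lambda_\bullet)$.

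Geometric realization preserves finite products, and group completion is symmetric monoidal \cite{GGN}. By Theorem \ref{thm:lattices}, realizing the mapping objects of $\widetilde\cB(\Lambda_\bullet)$ gives an $\infty$-category equivalent to $\cB$. The realization of $\cM_\emptyset(\Lambda_\bullet)$ is $\coprod_m\mathrm{BU}(m)$, whose group completion is $\ku$. We obtain a lax symmetric monoidal functor
$$F:\cB\to\Mod_\ku,\qquad F(S)=|\cM_S(\Lambda_\bullet)|^{\mathrm{gp}}.$$
\end{construction}

\begin{lemma}\label{lem:free}
Choose a point $o_s\in D_s$ for each $s$. Then $F(S)$ is free on the simple $\cR_S$-modules supported where $x_a=o_{s_a}$ and all roots of $z_{s,j}$ equal $o_s$. The group $\pi_0F(S)$ is the Grothendieck group of finite-dimensional modules with this support.
\end{lemma}
\begin{proof}
Work in one block. The support condition allows us to replace $\cR_S$ by the tensor product of the $R_{d_s}$ with the polynomial ring on the coefficients of the $z_{s,j}$. The condition can be read off from the central subalgebra generated by these coefficients and the symmetric polynomials. Translating the variables at $s$ is an automorphism, so we may assume $o_s=0$. Grade the coefficients so that the roots of $z_{s,j}$ have degree $2$. By (R2), we may pass to a Morita equivalent algebra $R'=\bigoplus_{i\ge0}R'_i$, where $R'_0$ is a product of copies of $\cc$.

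For $t\in[0,1]$, multiplication by $t^i$ on $R'_i$ is an algebra endomorphism. Pulling back along it scales supports by $t^2$, which preserves our condition because $D_s$ is convex. This gives a deformation retraction of the simplicial groupoid of modules onto the subgroupoid of $R'_0$-modules. The latter is a product of copies of $\cM_\emptyset(\Lambda_\bullet)$, one for each simple module supported at the origin. The retraction sends a module supported at the origin to its semisimplification.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:exist}]
The simple modules over a tensor product of $\cc$-algebras are, in finite dimension, the external products of simple modules. So $F$ is symmetric monoidal, by Lemma \ref{lem:free}. The same lemma shows that $F$ inverts every morphism consisting of one edge between two single boxes.

Let $\mathcal D$ be the colored operad of intervals and disjoint inclusions. Forming boxes from four families of intervals gives a functor
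$$\Env(\mathcal D)^{\times3}\times\Env(\mathcal D)^{\mathrm{op}}\to\cB$$
which is symmetric monoidal in each variable, compatibly. Composing with $F$ gives an object of $\coAlg_{\mathcal D}\Alg_{\mathcal D}\Alg_{\mathcal D}\Alg_{\mathcal D}(\Mod_\ku)$, which is locally constant in each variable. Locally constant $\mathcal D$-algebras are $\E1$-algebras \cite[Theorem 5.4.5.9]{HA}. By Dunn additivity \cite[Theorem 5.1.2.2]{HA}, we obtain a coalgebra $A^+$ in $\E3$-$\ku$-algebras. It is free as a $\ku$-module.

By Lemma \ref{lem:free} and (R3), $\pi_0A^+=\co(N)\otimes\Z[X^+]$, where $e^\lambda\in\Z[X^+]$ records the weight. We compute its structure using the two lattices of Lemma \ref{lem:nonempty}. For the product, take two boxes with the same $D$ and $J$ and with $I_1<I_2$. The factor $c_w$ is invariant under permutations, so it does not change the isomorphism class of the bimodule. The product is thus given by induction and addition of weights. The coproduct is given by restriction, with weights determined by \eqref{eq:pullback}:
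$$\Delta(fe^\lambda)=\sum f_{(1)}e^\lambda\otimes f_{(2)}e^{\lambda+\deg f_{(1)}}.$$
Since $(t_1n_1)(t_2n_2)=t_1t_2\,(t_2^{-1}n_1t_2)\,n_2$, this identifies $\pi_0A^+$ with a sub-bialgebra of $\co(B)$. The ring $\co(B)$ is obtained from it by inverting the $e^{\varpi_j}$. Lemma \ref{lem:etale} gives a lift of $B$, and Proposition \ref{prop:borel} gives a lift of $H$.
\end{proof}

\section{Power operations and Poisson-Lie structures}\label{sec:power}

\begin{theorem}\label{thm:obstruct}
If $H$ has an $\E3$-lift to $\ku$, then \eqref{eq:cartan} has a solution. If $H$ has an $\E4$-lift to $\ku$, then $H$ is a torus.
\end{theorem}

Let $A$ be an $\E3$-$\ku$-algebra which is free as a module, so that $\pi_*A=R[\beta]$, where $\beta$ is the Bott class. Dividing the Browder bracket by $\beta$ gives a Poisson bracket on $R$. For $p=2$ and $p=3$, respectively, put
$$\ell(x,y)=\{x,y\},\qquad \ell(x,y)=\{x,\{x,y\}\}+\{y,\{y,x\}\}.$$

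\begin{lemma}\label{lem:delta}
Let $p\in\{2,3\}$. There are a constant $c\in\FF_p$ and a function $\delta:R\to R/p$, natural in $A$, such that
\begin{equation}\label{eq:add}
\delta(x+y)=\delta(x)+\delta(y)+\sum_{0<i<p}\frac{x^iy^{p-i}}{i!\,(p-i)!}+c\,\ell(x,y).
\end{equation}
In a tensor product of such algebras, $\delta(x\otimes y)=x^p\otimes\delta(y)+\delta(x)\otimes y^p$.
\end{lemma}
\begin{proof}
Localize at $p$. Let $C$ be the space of ordered configurations of $p$ points in $\RR^3$, and let $Y=C/\Sigma_p$. The reduced cohomology of $Y$ is a single $\Z/p$ in degree $2p-2$, pulled back isomorphically from $B\Sigma_p$. For $p=2$ this holds because $Y\simeq\RR P^2$, and for $p=3$ see \cite[\S5]{Coh}. The Chern class $c_{p-1}$ of the permutation bundle generates this group. The K-theory class of that bundle is the transfer $\mathrm{tr}(1)$ along $C\to Y$. It follows that
$$\ku^0(Y)=\Z_{(p)}\oplus\FF_p\varepsilon,\qquad\varepsilon=\mathrm{tr}(1)-p,\qquad\varepsilon^2=0.$$
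An element $x\in R$ has a total power $P(x)\in A^0(Y)=R\otimes\ku^0(Y)$. Define $\delta$ by $P(x)=x^p+\delta(x)\varepsilon$. The formula for tensor products follows from $P(x\otimes y)=P(x)\otimes P(y)$.

The homology of $C$ is the group $\mathrm{Pois}(p)$ of multilinear Poisson polynomials \cite{Coh}. Poisson monomials are represented by stable maps from spheres. The relations among them in homology hold in stable homotopy up to torsion, and so they hold in the torsion-free group $\ku_*(C)$. Thus $\ku^0(C)$ is $\Sigma_p$-equivariantly dual to $\mathrm{Pois}(p)$, and $1$ is the coefficient of $x_1\cdots x_p$. The $\varepsilon$-component of the transfer is therefore a symmetric element $\Theta\in\mathrm{Pois}(p)\otimes\FF_p$, whose bracket-free term is $x_1\cdots x_p$.

The difference $P(x+y)-P(x)-P(y)$ is the sum over $0<i<p$ of the transfers of the mixed powers from $C/(\Sigma_i\times\Sigma_{p-i})$. These groups have order prime to $p$, so
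$$\delta(x+y)-\delta(x)-\delta(y)=\sum_{0<i<p}\frac{\Theta(x,\dots,x,y,\dots,y)}{i!\,(p-i)!},$$
where $x$ occurs $i$ times. This proves \eqref{eq:add} for $p=2$. For $p=3$, the monomials with one bracket span $\mathrm{Ind}_{\Sigma_2}^{\Sigma_3}(\mathrm{sgn})$, which has no invariants modulo $3$. The part of $\Theta(x,x,y)$ with two brackets is a multiple of $\{x,\{x,y\}\}$, and symmetry gives \eqref{eq:add}.
\end{proof}

\begin{setup}
Now let $A$ be an $\E3$-lift of $H$. Let $\m\subseteq R=\co(H)$ be the augmentation ideal, and let $\h$ be the Lie algebra of $H$ over $\Z$. The coproduct is a Poisson map, so $H$ is a Poisson-Lie group \cite{Dri}. Explicitly, for $f\in R$ define $u_f:H\to\h^*$ by $\pdb{Y,u_f(g)}=\partial_sf(e^{sY}g)|_{s=0}$. Then
$$\{f,f'\}=\pi(u_f,u_{f'}),\qquad \pi:H\to\wedge^2\h,\qquad\pi(gg')=\pi(g)+\Ad_g\pi(g').$$
In particular $\{R,R\}\subseteq\m$, and $\h^*=\m/\m^2$ is a Lie algebra. Since $H_\QQ$ is linearly reductive, $\pi(g)=\Ad_gr-r$ for some $r\in\wedge^2\h_\QQ$.

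Choose root vectors with $[e_\alpha,e_{-\alpha}]=\alpha^\vee$. The root decomposition gives $\h^*=X\oplus\bigoplus_\alpha\Z e_\alpha^*$. Put $r_\alpha=r(e_\alpha^*,e_{-\alpha}^*)$. The coadjoint action of $e_\alpha$ sends $e_\alpha^*$ to $\alpha$, and sends $\lambda\in X$ to $-\pdb{\lambda,\alpha^\vee}e_{-\alpha}^*$. Hence
\begin{equation}\label{eq:integral}
\pdb{e_\alpha,[e_\alpha^*,\lambda]}=(\mathrm{ad}_{e_\alpha}r)(e_\alpha^*,\lambda)=r_\alpha\pdb{\lambda,\alpha^\vee}-r(\alpha,\lambda),
\end{equation}
and this number is an integer.

Fix a root $\alpha$, with root subgroup $x(t)$, and write $e=e_\alpha$ and $\xi=e_\alpha^*$. Write a big cell as a product with this subgroup as its first factor, and let $f$ be the first coordinate. Then
\begin{equation}\label{eq:f}
f(x(t)g)=t+f(g),\qquad f(1)=0,\qquad u_f(1)=\xi.
\end{equation}
Only a finite jet of $f$ at the identity will matter. So we may take $f\in R$, with \eqref{eq:f} holding to sufficiently high order. Put $u=u_f$ and $D=\{f,-\}$. Then $\pdb{e,u}=1$, and
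$$u(x(t))=\Ad^*_{x(t)}\xi=\xi+t\xi_1+t^2\xi_2,\qquad\text{with }\xi_1=\alpha.$$
\end{setup}

\begin{lemma}\label{lem:psi}
For $p=2,3$, the following integer $\Psi_p$ is prime to $p$:
\begin{align*}
\Psi_2&=\pdb{e,[\xi,\xi_1]},\\
\Psi_3&=\pdb{e,[\xi,[\xi,\xi_2]]+[\xi_1,[\xi_1,\xi]]}-\big(\text{coefficient of $t^2$ in }\pdb{e,[u,Du]}(x(t))\big).
\end{align*}
\end{lemma}
\begin{proof}
By naturality, $\Delta\delta(f)=\delta(\Delta f)$. Evaluate at $(x(s),x(t))$ in $\FF_p[s,t]/(s^2,t^p)$, and take the coefficient of $st^{p-1}$. The left side is a polynomial in $s+t$, so it gives zero.

Write $\Delta f=1\otimes f+U$ and $U=f\otimes1+V$, with $V\in\m\otimes\m$. The ideal $\m^2\otimes R$ is Poisson and evaluates to zero. Modulo this ideal, $\m\otimes R$ becomes $\h^*\otimes R$ with its pointwise bracket, and $\{1\otimes f,-\}$ acts as $D$. The elements $U$, $f\otimes1$ and $V$ become $u$, $\xi$ and $u-\xi$.

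First, $\delta(V)$ evaluates to zero. This holds for decomposable tensors by Lemma \ref{lem:delta}. It holds for their sums, because $p$-fold products and brackets of elements of $\m\otimes\m$ lie in $\m^2\otimes R+\m\otimes\m^p$. The terms $\delta(f\otimes1)$ and $\delta(1\otimes f)$ depend on one variable only. Now apply \eqref{eq:add} to the two sums above. Since $1\otimes f$, $U$ and $V$ evaluate to $t$, $s$ and $0$, we get
$$0=\frac1{(p-1)!}+c\cdot\big(\text{coefficient of $st^{p-1}$ in }\ell(1\otimes f,U)+\ell(f\otimes1,V)\big).$$
In $\h^*\otimes R$, the term $\ell(1\otimes f,U)$ is $Du$ for $p=2$ and $D^2u-[u,Du]$ for $p=3$. The other term is $\ell(\xi,u-\xi)$. Taking the coefficient of $s$ means pairing with $e$, which kills $Du$ and $D^2u$. So the coefficient in parentheses is $\Psi_p$.
\end{proof}

\begin{lemma}\label{lem:two}
For every root $\alpha$, we have $r_\alpha\in\frac12+\Z$, and
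$$\nu_\alpha=\tfrac12\alpha^\vee-r(\alpha,-)|_X$$
is a cocharacter. The Dynkin diagram of $H$ has no double bond.
\end{lemma}
\begin{proof}
By \eqref{eq:integral}, $\Psi_2=2r_\alpha$, and this is odd. The integrality of $\nu_\alpha$ then follows from \eqref{eq:integral}. A double bond gives orthogonal short roots $\alpha,\gamma$ whose sum is a root. Then $\alpha^\vee+\gamma^\vee=2(\alpha+\gamma)^\vee$, so $\nu_\alpha+\nu_\gamma-\nu_{\alpha+\gamma}=\frac12(\alpha+\gamma)^\vee$. This pairs with $\alpha$ to give $\frac12$, a contradiction.
\end{proof}

For the prime $3$ we use the Drinfeld double $\fd=\h\oplus\h^*$ \cite{Dri}. It is a Lie algebra over $\Z$ with an invariant symmetric form, for which $\h$ and $\h^*$ are isotropic subalgebras in duality. The group $H$ acts on $\fd$ by $\Ad$ on $\h$, and by
$$g\cdot\psi=\Ad^*_g\psi+\pi(g)(\Ad_g^*\psi,-)\qquad(\psi\in\h^*).$$
The derivative of this action is the adjoint action of $\h$. So $\omega(a,b,c)=\pdb{a,[b,c]}$ is an $H$-invariant integral alternating form, vanishing on $\h$ and on $\h^*$. Write $\sa=[e,-]$, acting on $\fd$.

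\begin{lemma}\label{lem:double}
$\Psi_3\equiv-\omega(\xi,\sa\xi,\sa^2\xi)\pmod3$.
\end{lemma}
\begin{proof}
Write $\sa\xi=\xi_1+\eta$ and $\sa\xi_1=2\xi_2+\zeta$, with $\eta,\zeta\in\h$. At $g=x(t)$, let $Y_1$ be the $\h$-component of $\sa u(g)$, and let $Y_2=\pi(g)(u(g),-)$. Put $y(t)=\Ad_g^{-1}Y_2=(\Ad_g^{-1}\pi(g))(\xi,-)$. The cocycle identity gives $y'(t)=\Ad_g^{-1}Y_1$. Hence, with $\chi=\zeta-\sa\eta$,
$$y'=\eta+t\chi+O(t^2),\qquad y=t\eta+\tfrac12t^2\chi+O(t^3).$$
The form $b(Y,Y')=\partial_{s_1}\partial_{s_2}f(e^{s_1Y}e^{s_2Y'})|_0$ is integral, and $b(Y,Y')-b(Y',Y)=\omega(\xi,Y,Y')$. By \eqref{eq:f},
$$\pdb{e,[u,Du]}(g)=\pdb{Y_1,Du(g)}=\partial_{s_1}\partial_{s_2}f(e^{s_1Y_1}e^{s_2Y_2}g)|_0=b(y',y).$$
Its coefficient of $t^2$ is $\frac12b(\eta,\chi)+b(\chi,\eta)\equiv-\omega(\xi,\eta,\chi)$. Writing $\omega_\xi=\omega(\xi,-,-)$, we find
$$-\Psi_3\equiv\omega_\xi(\eta,\xi_2)+\omega_\xi(\xi_1,\zeta)-\omega_\xi(\eta,\zeta)+\omega_\xi(\eta,\sa\eta).$$
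On the other hand, $\sa$-invariance of $\omega$ on $(\xi,\xi_1,\eta)$ gives $\omega_\xi(\xi_1,\sa\eta)=\omega_\xi(\eta,2\xi_2+\zeta)$. Therefore
\begin{align*}
\omega(\xi,\sa\xi,\sa^2\xi)&=\omega_\xi(\xi_1+\eta,\,2\xi_2+\zeta+\sa\eta)\\
&=4\omega_\xi(\eta,\xi_2)+\omega_\xi(\xi_1,\zeta)+2\omega_\xi(\eta,\zeta)+\omega_\xi(\eta,\sa\eta).
\end{align*}
The two expressions agree modulo $3$.
\end{proof}

\begin{lemma}\label{lem:three}
The Dynkin diagram of $H$ has no component of type $G_2$.
\end{lemma}
\begin{proof}
The map $\iota(\psi)=\psi-r(\psi,-)$ is an $H$-equivariant embedding $\h_\QQ^*\to\fd_\QQ$ with isotropic image. So $\omega(Y,\iota\psi,\iota\psi')=0$ for $Y\in\h$, and $\varphi=\iota^*\omega$ is an invariant alternating form on $\h^*_\QQ$.

Let $\gamma$ be a root. In the $T$-module $\fd$, the weight $-\gamma$ component of $e_\gamma^*$ is $\iota e_\gamma^*+r_\gamma e_{-\gamma}$. The weight zero component of $\gamma$ is $\iota\gamma+r(\gamma,-)|_X$. Both lie in $\fd$, so Lemma \ref{lem:two} gives $\iota e_\gamma^*,\iota\gamma\in\frac12\fd$.

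Suppose there is a component of type $G_2$. On a simple Lie algebra, the invariant alternating $3$-forms are the multiples of the Cartan form. So there is $\kappa\in\QQ$ such that, for roots $\gamma,\lambda$ of this component,
$$\varphi(e_\gamma^*,\lambda,e_{-\gamma}^*)=\kappa\pdb{\lambda,\gamma^\vee}/n_\gamma^2.$$
Here $n_\gamma$ is the value of the normalized Killing form on $(e_\gamma,e_{-\gamma})$, which is $1$ for long $\gamma$ and $3$ for short $\gamma$. The left side is $3$-integral. Taking $\gamma$ short and $\pdb{\lambda,\gamma^\vee}=1$ gives $\kappa\in9\Z_{(3)}$.

Now let $\alpha$ be a long root of this component. The only pair of weights of $\fd$ with sum $-2\alpha$ is $(-\alpha,-\alpha)$. So in $\omega(\xi,\sa\xi,\sa^2\xi)$ we may replace $\xi$ by its weight $-\alpha$ component. This gives
\begin{align*}
\omega(\xi,\sa\xi,\sa^2\xi)&=-2\,\omega(\iota e_\alpha^*+r_\alpha e_{-\alpha},\ \iota\alpha+r_\alpha\alpha^\vee,\ \iota e_{-\alpha}^*+r_\alpha e_\alpha)\\
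&=-2(2\kappa+6r_\alpha^2)\equiv0\pmod3,
\end{align*}
contradicting Lemmas \ref{lem:psi} and \ref{lem:double}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:obstruct}]
By Lemmas \ref{lem:two} and \ref{lem:three}, the Cartan matrix is symmetric. Since $r$ is alternating, the cocharacters of Lemma \ref{lem:two} satisfy \eqref{eq:cartan}. For an $\E4$-lift, the bracket of the underlying $\E3$-algebra vanishes. Then $\Psi_2=0$ for every root, so there are no roots.
\end{proof}

\section{Proof of the classification}\label{sec:end}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Base change from free $\ku$-modules to free $\KU$-modules is a symmetric monoidal equivalence, because mapping spaces only see connective covers. So lifts to $\ku$ and to $\KU$ are the same thing. The remaining assertions are Theorems \ref{thm:exist} and \ref{thm:obstruct}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
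Suppose $H$ is simply-laced, and let $(-,-)$ be the invariant form on $\QQ\Phi$ for which roots have square $2$. The lattice $X_0=X\cap\QQ\Phi$ is a direct summand of $X$. So \eqref{eq:cartan} is solvable if and only if there is a bilinear form $L$ on $\QQ\Phi$, integral on $\Z\Phi\times X_0$, with $L+L^{\mathsf T}=(-,-)$.

For (a), the index $m=[X_0:\Z\Phi]$ is odd. Choose an integral form $L_0$ on $\Z\Phi$ with $L_0+L_0^{\mathsf T}=(-,-)$. Then $L=mL_0+\frac{1-m}2(-,-)$ has the required properties.

For (b), the case of odd $n$ follows from (a). If $L$ exists, $\lambda\in X$ and $n\lambda\in\Z\Phi$, then $L(n\lambda,\lambda)=n(\lambda,\lambda)/2$ is an integer. For the first fundamental weight of $\SL_n$, this number is $(n-1)/2$. For the minuscule weight of $E_7$ and $n=2$, it is $3/2$.

For (c), choose a lattice $\Z\Phi\subseteq X'\subseteq X$ such that $X'/\Z\Phi$ is a complement to the $2$-primary torsion in $X/\Z\Phi$. The corresponding central isogeny $H\to H'$ is \'etale over $\Z[1/2]$, and $H'$ lifts by (a). Apply Lemma \ref{lem:etale}.
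\end{proof}

\end{document}
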